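\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem*{bthm}{Blass's Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{fct}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\conc}{{}^\frown}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFA}{\mathsf{ZFA}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}

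\title{Bases over a single field imply the axiom of choice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a field $F$, let $\B(F)$ be the statement that every vector space over $F$ has a basis.
We prove in $\ZF$ that $\B(F)$ implies the Axiom of Choice, whatever the field $F$.
Blass showed in 1984 that Choice follows if $\B(F)$ holds for all fields at once. Our result settles the problem for a fixed field, such as $\Q$, $\R$ or the two-element field.
We also show that $V=\HOD$ if and only if every ordinal definable rational vector space has an ordinal definable basis.
The main tool is a theorem on additive colorings of pairs.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

A \emph{basis} of a vector space is a maximal linearly independent subset, or equivalently a linearly independent spanning set.
Given a field $F$, we write
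\[
\B(F) \iff \text{every vector space over $F$ has a basis.}
\]
The Axiom of Choice ($\AC$) implies $\B(F)$ for each $F$. A converse was proved in \cite{blass}.

\begin{bthm}[$\ZF$]
If $\B(F)$ holds for every field $F$, then $\AC$ holds.
\end{bthm}

Blass's proof uses a field of rational functions whose variables are the objects among which one has to choose. The field therefore changes with the instance of $\AC$.

\medskip

Can the field be fixed in advance? This question has been studied since the appearance of Blass's Theorem; see \cite{howard,morillon,howard-tachtsis}, and \cite{schechter} for the case $F=\R$. To our knowledge it had not been answered for any field. We show that the answer is positive for all of them.

\begin{thm}[$\ZF$]\label{t.main}
Let $F$ be any field. The following are equivalent.
\begin{enumerate}[(a)]
\item\label{i.ac} The Axiom of Choice.
\item\label{i.basis} Every vector space over $F$ has a basis.
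\item\label{i.fd} Every vector space over $F$ is a direct sum of finite-dimensional subspaces.
\item\label{i.summand} Every vector space over $F$ is isomorphic to a direct summand of a space with a basis.
\end{enumerate}
\end{thm}

We do not assume that $F$ can be well-ordered, or even linearly ordered.
The proof uses the Axiom of Foundation. Although Blass's Theorem has recently been given a proof without Foundation \cite{fmr}, this is impossible for Theorem~\ref{t.main}; see Example~\ref{e.atoms}.

For a fixed field, $\AC$ had previously been derived from statements which give some control over the basis.
Bleicher \cite{bleicher} treated the statement that every subspace has a complement.
Halpern \cite{halpern} treated the statement that every spanning set contains a basis; Keremedis \cite{keremedis} showed that here the two-element field $\mathbb F_2$ suffices, and Howard \cite{howard} that any one field does.
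From $\B(F)$ itself only weak choice principles had been obtained. For instance, by results of Morillon \cite{morillon}, $\B(\mathbb F_2)$ implies choice for families of pairs, and $\B(\Q)$ implies choice for families of linear orders isomorphic to $\mathbb Z$.

Taking $F$ to be a prime field in \ref{i.fd}, we see that two classical structure theorems for abelian groups also have the full strength of $\AC$.

\begin{cor}[$\ZF$]
Let $p$ be a prime. Each of the following is equivalent to $\AC$: every abelian group of exponent $p$ is a direct sum of cyclic subgroups; every torsion-free divisible abelian group is a direct sum of subgroups isomorphic to $\Q$.
\end{cor}

\medskip

We derive Theorem~\ref{t.main} from a result about colorings of pairs.

\begin{dfn}
Let $X$ be a non-empty set and $K$ a vector space. A map $c\colon X^2\to K$ is an \emph{additive coloring} if
\[
c(x,y)+c(y,w)=c(x,w)\qquad\text{for all $x,y,w\in X$.}
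\]
A \emph{potential} for $c$ is a map $t\colon X\to K$ such that $c(x,y)=t(x)-t(y)$ for all $x,y\in X$.
\end{dfn}

Any point $x_0\in X$ gives the potential $t(x)=c(x,x_0)$. The problem is to define a potential without being given a point.
For example, let $X\subseteq {}^\omega 2$ be a class of the relation $E_0$ of eventual equality, and let $K$ be the $\mathbb F_2$-space of eventually zero sequences. The potentials for $c(x,y)=x-y$ are exactly the maps $x\mapsto x-x_0$ with $x_0\in X$, so to define one is to choose an element of $X$.

In the next theorem, $\OD_p$ is the class of sets which are ordinal definable from $p$. The remaining terminology is explained in \S\ref{s.prelim}.

\begin{thm}[$\ZF$]\label{t.coloring}
Let $\lambda$ be an ordinal, $J$ and $X$ non-empty sets, $K$ a subspace of $E=F^J$, and $\langle c_z \mid z\in{}^\lambda 2\rangle$ a summable family of additive colorings $X^2\to K$.
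Let $\mu$ be a mean on $X$ and $\rho\colon E^\lambda\to E^{(\lambda)}$ a retraction.
Suppose that $F$ and all of these objects are in $\OD_p$.

If $c_z$ has a potential in $\OD_p$ for each $z\in{}^\lambda 2\cap\OD_p$, then $\sum_{z\in{}^\lambda 2} c_z$ has a potential in $\OD_p$.
\end{thm}

Nothing is assumed here about the potentials of $c_z$ for undefinable $z$. This is what allows us to produce definable points.

The proof has a parallel in Schrittesser's work \cite{schrittesser} on definable maximal discrete sets. He partitions pairs of transfinite sequences by means of the following function.

\begin{dfn}
For distinct sequences $w,z$ of length $\lambda$, let $\Delta(w,z)$ be the first coordinate at which they differ.
\end{dfn}

The colorings in \cite{schrittesser} cannot be made homogeneous, but they can be brought into a simple form on all level sets of $\Delta$ simultaneously. Definable choices are then made by following leftmost branches, and this produces a maximal discrete set.
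A basis is a maximal discrete set for the hypergraph of finite linearly dependent sets, and we pass from such a set back to a choice function.
We take the leftmost branch $z$ along which a definable potential fails to exist, cut the coloring according to $\Delta(\,\cdot\,,z)$, and find potentials for all but finitely many of the pieces simultaneously.
No forcing is involved. The simultaneous treatment of the pieces, achieved by fusion in \cite{schrittesser}, is achieved here by the retraction $\rho$.

\medskip

The argument defines a well-ordering from a basis, and so it has content even in the presence of $\AC$.

\begin{thm}[$\ZF$]\label{t.hod}
$V=\HOD$ if and only if every ordinal definable vector space over $\Q$ has an ordinal definable basis.
\end{thm}

Bases for the familiar spaces are not enough for such conclusions. A basis of $\R$ over $\Q$ can exist while $\R$ has no well-ordering \cite{bswy}. In the extension of $L$ by an $\omega_2$-iteration of Sacks forcing, every analytic hypergraph on a Polish space has a $\mathbf\Delta^1_2$ maximal discrete set; this is due to Schrittesser \cite{schrittesser} for graphs and to Schilhan \cite{schilhan} in general.

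\subsection*{Organization of the paper}
Notation and two standard facts are collected in \S\ref{s.prelim}.
In \S\ref{s.extend} and \S\ref{s.retract} we show how bases give rise to means and retractions, and in \S\ref{s.potentials} we prove Theorem~\ref{t.coloring}.
Theorem~\ref{t.main} is proved in \S\ref{s.main}, by way of a local version.
Theorem~\ref{t.hod} and the example concerning Foundation are in \S\ref{s.further}, and \S\ref{s.questions} contains some questions.

\section{Preliminaries}\label{s.prelim}

We work in $\ZF$ and fix a field $F$. All vector spaces are over $F$.
The set ${}^\lambda 2$ of binary sequences of length $\lambda$ is ordered lexicographically.

\subsection*{Linear algebra}
For a vector space $E$ and a set $J$, let $E^J$ be the space of all functions $J\to E$. For $w\in E^J$ let $\supp(w)=\{j\mid w(j)\neq 0\}$, and let $E^{(J)}$ be the subspace of functions with finite support.

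A \emph{functional} is a linear map into $F$.
A \emph{retraction} of a space onto a subspace $U$ is a linear map into $U$ which is the identity on $U$.
A \emph{mean} on a non-empty set $X$ is a functional on $F^X$ which sends each constant function to its value. No positivity is required.

Finite-dimensional linear algebra needs only finitely many choices, and we use it freely. In particular, a functional on a subspace of a finite-dimensional space extends to the whole space.

A family $\langle f_i\mid i\in I\rangle$ of functions from a set into a vector space is \emph{summable} if at each point only finitely many $f_i$ are non-zero. Then $\sum_{i\in I'}f_i$ is defined pointwise for every $I'\subseteq I$. Such sums of linear maps are linear, and such sums of additive colorings are additive.

\subsection*{Resolutions}
We use bases only through the following notion.

\begin{dfn}
A \emph{resolution} of a vector space $W$ is a summable family $\langle e_i\mid i\in I\rangle$ of linear maps $W\to W$, each with finite-dimensional range, whose sum is the identity.
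\end{dfn}

\begin{lem}\label{l.resolution}
Let $W$ be a vector space.
\begin{enumerate}
\item\label{i.res.basis} A basis of $W$, or a decomposition of $W$ as a direct sum of finite-dimensional subspaces, determines a resolution of $W$.
\item\label{i.res.retract} If $\langle e_i\mid i\in I\rangle$ is a resolution of $W$ and $r\colon W\to U$ is a retraction, then $\langle (r\circ e_i)\res U\mid i\in I\rangle$ is a resolution of $U$.
\item\label{i.res.functional} If $W$ has a resolution and $v\in W$ is non-zero, there is a functional $\ell$ on $W$ with $\ell(v)=1$.
\end{enumerate}
\end{lem}
\begin{proof}
A basis decomposes $W$ into lines, and the projections onto the summands of a decomposition as in \eqref{i.res.basis} form a resolution. Item \eqref{i.res.retract} is immediate. For \eqref{i.res.functional}, take $i$ with $e_i(v)\ne0$ and compose $e_i$ with a functional on $\ran(e_i)$ which sends $e_i(v)$ to $1$.
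\end{proof}

\subsection*{Definability}
We say that an object \emph{can be defined from} certain others if it is defined by a formula whose parameters are these objects, the field $F$, and ordinals.
For the first fact below see \cite[Chapter~13]{jech-st}. The second is due to H.~Rubin; see \cite[Theorem~9.1]{jech-ac}.

\begin{fct}\label{f.od}
The class $\OD_p$ is definable and has a definable well-ordering, both uniformly in $p$. Any set definable from finitely many members of $\OD_p$ is in $\OD_p$.
\end{fct}

\begin{fct}\label{f.rubin}
If ${}^\lambda 2$ can be well-ordered for every ordinal $\lambda$, then $\AC$ holds.
\end{fct}

\section{Additive colorings}\label{s.colorings}

\subsection{Extending functionals}\label{s.extend}

We shall have to extend many functionals at the same time.

\begin{dfn}
An \emph{extender} for a vector space $G$ is a function which assigns to each functional $f$ on a subspace of $G$ a functional $\hat f\supseteq f$ on $G$.
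\end{dfn}

Applied to each coordinate, an extender also extends every linear map from a subspace of $G$ into a space $F^J$ to a linear map $G\to F^J$.

The next lemma is in essence due to Morillon \cite{morillon}, and the use of a reduced power goes back to Luxemburg \cite{luxemburg}. We include the proof since we need this uniform version.

\begin{lem}\label{l.extender}
From a vector space $G$ one can define a vector space $R(G)$ and a non-zero vector $\one\in R(G)$ with the following property. If $\ell$ is a functional on $R(G)$ with $\ell(\one)=1$, then an extender for $G$ can be defined from $G$ and $\ell$.
\end{lem}
\begin{proof}
Let $\mathcal F$ be the set of functionals on subspaces of $G$.
Let $P$ be the set of pairs $(H,\varphi)$ such that $H$ is a finite-dimensional subspace of $G$, $\varphi$ is a function on a finite subset of $\mathcal F$, and for each $f\in\dom(\varphi)$, $\varphi(f)$ is a functional on $H$ which agrees with $f$ on $H\cap\dom(f)$.
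For finite $a\subseteq G$ and finite $d\subseteq\mathcal F$, put
\[
P_{a,d}=\{(H,\varphi)\in P\mid a\subseteq H\text{ and } d\subseteq\dom(\varphi)\}.
\]
This set is non-empty: take $H$ to be the span of $a$ and make finitely many extensions. Moreover $P_{a,d}\cap P_{a',d'}=P_{a\cup a',d\cup d'}$.
Hence the functions in $F^P$ which vanish on some $P_{a,d}$ form a subspace $N$, and the constant function $1$ is not in $N$.
Let $R(G)=F^P/N$ and let $\one$ be the class of this constant function.

For $f\in\mathcal F$ and $v\in G$, let $[f,v]\in R(G)$ be the class of the function which takes the value $\varphi(f)(v)$ at $(H,\varphi)\in P_{\{v\},\{f\}}$ and is zero elsewhere.
The map $v\mapsto[f,v]$ is linear, because each instance of linearity involves finitely many vectors and so holds throughout some $P_{a,\{f\}}$.
If $v\in\dom(f)$, then $[f,v]=f(v)\one$.
Thus $\hat f(v)=\ell([f,v])$ defines an extender.
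\end{proof}

\subsection{Retracting a product onto a sum}\label{s.retract}

The following lemma adapts to $\ZF$ a counting argument from module theory. Faith and Walker \cite{faith-walker} use decompositions into summands of bounded size to show that direct sums of injective modules are injective; compare also \cite{chase}.

Given a vector space $E$ and an ordinal $\lambda$, let $\kappa(E,\lambda)$ be the least ordinal which is not the range of a partial function on the set
\[
T={}^{<\omega}(\lambda\times E)\times\omega .
\]
It exists by Hartogs' Theorem, since the range of such a function injects into $\mathcal P(T)$. It is not zero.

\begin{lem}\label{l.retraction}
Let $J$ be a non-empty set and $\lambda$ an ordinal. Put $E=F^J$, $\kappa=\kappa(E,\lambda)$ and $G=E^\kappa$.
From $J$, a resolution of $G$ and an extender for $G$ one can define a retraction $\rho\colon E^\lambda\to E^{(\lambda)}$.
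\end{lem}
\begin{proof}
Let $\langle e_i\mid i\in I\rangle$ be the resolution. For $\xi<\kappa$, let $\iota_\xi\colon E\to G$ be the inclusion of the $\xi$th coordinate, and let
\[
I(\xi)=\{i\in I\mid e_i\circ\iota_\xi\neq0\}.
\]
We define ordinals $\xi_\alpha<\kappa$ by recursion on $\alpha<\lambda$. Given $\langle\xi_\beta\mid\beta<\alpha\rangle$, put
\[
I_\alpha=\bigcup_{\beta<\alpha}I(\xi_\beta),\qquad H_\alpha=\sum_{i\in I_\alpha}\ran(e_i).
\]

\begin{claim}
There is $\xi<\kappa$ such that $\ran(\iota_\xi)\cap H_\alpha=\{0\}$.
\end{claim}
\begin{proof}[Proof of claim]
For $\sigma\in{}^{<\omega}(\alpha\times E)$, let $H(\sigma)$ be the sum of the spaces $\ran(e_i)$ for those $i$ such that $e_i(\iota_{\xi_\beta}(v))\neq0$ for some entry $(\beta,v)$ of $\sigma$.
There are finitely many such $i$, so $H(\sigma)$ is finite-dimensional.
A vector of $H_\alpha$ involves only finitely many $i\in I_\alpha$, so it lies in some $H(\sigma)$.

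Non-zero vectors taken from distinct spaces $\ran(\iota_\xi)$ are linearly independent. Therefore
\[
Z(\sigma)=\{\xi<\kappa\mid\ran(\iota_\xi)\cap H(\sigma)\neq\{0\}\}
\]
is finite. Sending $(\sigma,n)$ to the $n$th element of $Z(\sigma)$, when there is one, gives a partial function on $T$ with range $\bigcup_\sigma Z(\sigma)$.
By the choice of $\kappa$, some $\xi<\kappa$ is not in this range.
\end{proof}

Let $\xi_\alpha$ be the least ordinal as in the claim. If $\beta<\alpha$, then $\{0\}\neq\ran(\iota_{\xi_\beta})\subseteq H_\alpha$, so $\xi_\beta\ne\xi_\alpha$.

For $\alpha<\lambda$ define $\pi_\alpha\colon G\to G$ by
\[
\pi_\alpha=\sum_{i\in I(\xi_\alpha)\setminus I_\alpha}e_i .
\]
The index sets in these sums are pairwise disjoint, so the family $\langle\pi_\alpha\mid\alpha<\lambda\rangle$ is summable. As $I(\xi_\beta)\subseteq I_\alpha$ for $\beta<\alpha$, we have
\begin{equation}\label{e.triangular}
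\pi_\alpha\circ\iota_{\xi_\beta}=0\qquad\text{whenever $\beta<\alpha$.}
\end{equation}
For $v\in E$, the vector $\iota_{\xi_\alpha}(v)-\pi_\alpha(\iota_{\xi_\alpha}(v))$ is a sum of terms $e_i(\iota_{\xi_\alpha}(v))$ with $i\in I_\alpha$, and so lies in $H_\alpha$.
By the choice of $\xi_\alpha$ it follows that $\pi_\alpha\circ\iota_{\xi_\alpha}$ is injective.
Its inverse is a linear map from a subspace of $G$ onto $E=F^J$. Let $r_\alpha\colon G\to E$ be the extension of this inverse given by the extender. Then
\begin{equation}\label{e.diagonal}
r_\alpha\circ\pi_\alpha\circ\iota_{\xi_\alpha}=\mathrm{id}_E .
\end{equation}

Let $\iota\colon E^\lambda\to G$ be the linear map which places $w(\alpha)$ at coordinate $\xi_\alpha$ for each $\alpha<\lambda$, and $0$ at all other coordinates. Define
\[
Q(w)=\big\langle r_\alpha(\pi_\alpha(\iota(w)))\mid\alpha<\lambda\big\rangle .
\]
Since the $\pi_\alpha$ are summable, $Q$ is a linear map from $E^\lambda$ into $E^{(\lambda)}$.

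We check that $Q_0=Q\res E^{(\lambda)}$ is a bijection of $E^{(\lambda)}$.
Let $w\in E^{(\lambda)}$ be non-zero and let $\beta=\max\supp(w)$. By \eqref{e.triangular} and \eqref{e.diagonal},
\begin{equation}\label{e.top}
Q(w)(\alpha)=w(\alpha)\qquad\text{for all $\alpha\geq\beta$.}
\end{equation}
In particular $Q(w)\neq0$, so $Q_0$ is injective.
If $Q_0$ were not onto, take $w\in E^{(\lambda)}\setminus\ran(Q_0)$ with $\beta=\max\supp(w)$ as small as possible. By \eqref{e.top} the support of $w-Q(w)$ is contained in $\beta$. Hence $w-Q(w)\in\ran(Q_0)$, and so $w\in\ran(Q_0)$, a contradiction.

Now $\rho=Q_0^{-1}\circ Q$ is the required retraction.
\end{proof}

\subsection{Definable potentials}\label{s.potentials}

Throughout this subsection $\lambda$, $J$, $X$, $K$, $E$, $\mu$, $\rho$ and $p$ are as in Theorem~\ref{t.coloring}.
Call an additive coloring $X^2\to K$ \emph{exact} if it has a potential $t\colon X\to K$ in $\OD_p$. The sum of two exact colorings is exact.

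We first deal with well-ordered families of colorings.

\begin{lem}\label{l.strata}
Let $\langle d_\xi\mid\xi<\lambda\rangle\in\OD_p$ be a summable family of additive colorings $X^2\to K$.
There is a finite set $D\subseteq\lambda$ such that $\sum_{\beta\le\xi<\gamma}d_\xi$ is exact whenever $\beta<\gamma\leq\lambda$ and $[\beta,\gamma)\cap D=\emptyset$.
\end{lem}
\begin{proof}
Put $d(x,y)=\langle d_\xi(x,y)\mid\xi<\lambda\rangle$. By summability, $d$ is an additive coloring with values in $E^{(\lambda)}$.
Define $m\colon X\to E^\lambda$ by averaging over the second argument:
\[
m(x)(\xi)(j)=\mu\big(y\mapsto d_\xi(x,y)(j)\big)\qquad(\xi<\lambda,\ j\in J).
\]
For $x,x'\in X$ the difference $d(x,y)-d(x',y)=d(x,x')$ does not depend on $y$. As $\mu$ is a mean, $m(x)-m(x')=d(x,x')$.
Let $u=\rho\circ m\colon X\to E^{(\lambda)}$. Then $u\in\OD_p$, and since $\rho$ fixes $d(x,x')$,
\begin{equation}\label{e.u}
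u(x)(\xi)-u(x')(\xi)=d_\xi(x,x')\in K\qquad\text{for all $\xi<\lambda$.}
\end{equation}
By \eqref{e.u}, the set
\[
D=\{\xi<\lambda\mid u(x)(\xi)\notin K\}
\]
is the same for all $x\in X$. It is finite, being contained in $\supp(u(x))$.
If $[\beta,\gamma)$ is disjoint from $D$, then
\[
t(x)=\sum_{\beta\le\xi<\gamma}u(x)(\xi)
\]
defines a map $t\colon X\to K$ in $\OD_p$. By \eqref{e.u} it is a potential for $\sum_{\beta\le\xi<\gamma}d_\xi$.
\end{proof}

The function $\Delta$ reduces a family indexed by ${}^\lambda2$ to a well-ordered one.

\begin{proof}[Proof of Theorem~\ref{t.coloring}]
For a binary sequence $s$ of length at most $\lambda$, let
\[
c[s]=\sum_{w\in{}^\lambda2,\ w\supseteq s}c_w .
\]
Assume that $c[\emptyset]$ is not exact. We find $z\in{}^\lambda2\cap\OD_p$ such that $c_z$ is not exact.

Define $z\in{}^\lambda 2$ by recursion:
\[
z(\xi)=\begin{cases}0&\text{if $c[(z\res\xi)\conc0]$ is not exact,}\\ 1&\text{otherwise.}\end{cases}
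\]
By Fact~\ref{f.od}, $z\in\OD_p$. For $\xi<\lambda$ let
\[
d_\xi=\sum_{w\neq z,\ \Delta(w,z)=\xi}c_w .
\]
The family $\langle d_\xi\mid\xi<\lambda\rangle$ is summable and belongs to $\OD_p$. Let $D$ be the finite set given by Lemma~\ref{l.strata}.

We show by induction on $\gamma\le\lambda$ that $c[z\res\gamma]$ is not exact. For $\gamma=0$ this is our assumption.
Suppose $\gamma=\xi+1$. We have
\[
c[z\res\xi]=c[(z\res\xi)\conc0]+c[(z\res\xi)\conc1],
\]
and the left side is not exact. So one of the two summands is not exact, and $z(\xi)$ was defined so as to select such a summand.
Suppose $\gamma$ is a limit. As $D$ is finite, there is $\beta<\gamma$ with $[\beta,\gamma)\cap D=\emptyset$.
A sequence $w$ extends $z\res\beta$ but not $z\res\gamma$ exactly when $w\neq z$ and $\beta\le\Delta(w,z)<\gamma$. Thus
\[
c[z\res\beta]=c[z\res\gamma]+\sum_{\beta\le\xi<\gamma}d_\xi .
\]
The last term is exact and the left side is not, so $c[z\res\gamma]$ is not exact.

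For $\gamma=\lambda$ we conclude that $c[z]=c_z$ is not exact.
\end{proof}

\section{Well-orderings from bases}\label{s.main}

We prove Theorem~\ref{t.main} in a local form, in which a single vector space takes care of ${}^\lambda 2$.

Fix an ordinal $\lambda$ and put
\[
S={}^\lambda2,\qquad E=F^S,\qquad G=E^{\kappa(E,\lambda)}.
\]
For $x\in S$ let $\delta_x\in E$ be the characteristic function of $\{x\}$. For non-empty $X\subseteq S$ let
\[
K_X=\Big\{v\in F^{(S)}\;\Big|\;\supp(v)\subseteq X\text{ and }\sum_{x\in X}v(x)=0\Big\},
\]
a subspace of $E$. Such spaces of vectors with coefficient sum zero are the classical means of extracting finite subsets from complements of subspaces; see \cite{bleicher}.
Finally, form the external direct sum
\[
W(F,\lambda)=R(G)\oplus G\oplus\bigoplus_{\emptyset\ne X\subseteq S}K_X ,
\]
and regard the vector $\one\in R(G)$ of Lemma~\ref{l.extender} as an element of it. Both $W(F,\lambda)$ and $\one$ are definable from $F$ and $\lambda$.

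\begin{thm}\label{t.local}
Let $\bar e$ be a resolution of $W(F,\lambda)$ and let $\ell$ be a functional on $W(F,\lambda)$ with $\ell(\one)=1$. Then a well-ordering of ${}^\lambda2$ can be defined from $\bar e$ and $\ell$.
\end{thm}
\begin{proof}
Let $q=(F,\bar e,\ell)$. The following objects can be defined from $q$, the last two uniformly in $X$.
\begin{enumerate}[(i)]
\item An extender for $G$, by Lemma~\ref{l.extender}.
\item A retraction $\rho\colon E^\lambda\to E^{(\lambda)}$. Here Lemma~\ref{l.resolution}\eqref{i.res.retract} gives a resolution of the summand $G$, and we apply Lemma~\ref{l.retraction}.
\item A resolution $\langle e^X_i\mid i\in I\rangle$ of $K_X$, again by Lemma~\ref{l.resolution}\eqref{i.res.retract}.
\item A mean $\mu_X$ on $X$. To obtain it, embed $F^X$ in $E$ by extending functions by zero, and embed $E$ in $G$ as coordinate $0$. Apply the extender to the functional which sends each constant function in $F^X$ to its value, and restrict the result to $F^X$.
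\end{enumerate}

\begin{claim}
Every non-empty $X\subseteq S$ has an element in $\OD_{(q,X)}$.
\end{claim}
\begin{proof}[Proof of claim]
Write $p=(q,X)$ and suppose that $X\cap\OD_p=\emptyset$.

Let $I'=\{i\in I\mid e_i^X\neq0\}$. For $i\in I'$, the range of $e^X_i$ is a non-zero finite-dimensional subspace of $K_X$. The union of the supports of its members is therefore a non-empty finite subset of $X$. Let $z_i$ be its lexicographically least element.
For $z\in S$, define $c_z\colon X^2\to K_X$ by
\[
c_z(x,y)=\sum_{i\in I',\ z_i=z}e^X_i(\delta_x-\delta_y).
\]
Then $\langle c_z\mid z\in S\rangle$ is a summable family of additive colorings, it belongs to $\OD_p$, and
\[
\sum_{z\in S}c_z(x,y)=\delta_x-\delta_y .
\]

If $z\in S\cap\OD_p$, then $z\notin X$. So $c_z=0$, and the zero map is a potential for $c_z$.
Theorem~\ref{t.coloring}, applied with $J=S$, $K=K_X$ and $\mu=\mu_X$, now gives $t\colon X\to K_X$ in $\OD_p$ such that
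\[
\delta_x-\delta_y=t(x)-t(y)\qquad\text{for all $x,y\in X$.}
\]
Thus the vector $v=\delta_x-t(x)$ is the same for all $x\in X$, and so $v\in\OD_p$.
Its support is a finite subset of $X$. Since $t(x)\in K_X$, the coordinates of $v$ add up to $1$, so this subset is non-empty.
The lexicographically least element of $\supp(v)$ lies in $X\cap\OD_p$, a contradiction.
\end{proof}

Assign to each non-empty $X\subseteq S$ the first element of $X\cap\OD_{(q,X)}$ in the well-ordering of $\OD_{(q,X)}$.
By the uniformity in Fact~\ref{f.od}, this is a choice function on the non-empty subsets of $S$ which can be defined from $q$. Zermelo's recursion defines a well-ordering of $S$ from it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
By Zorn's Lemma \ref{i.ac} implies \ref{i.basis}, and \ref{i.basis} implies both \ref{i.fd} and \ref{i.summand}.
Assume \ref{i.fd} or \ref{i.summand}, and let $\lambda$ be any ordinal.
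By Lemma~\ref{l.resolution}, $W(F,\lambda)$ has a resolution, and it has a functional $\ell$ with $\ell(\one)=1$.
By Theorem~\ref{t.local}, ${}^\lambda2$ can be well-ordered. Hence $\AC$ holds by Fact~\ref{f.rubin}.
\end{proof}

\begin{rem}
Commutativity of $F$ has not been used. Theorem~\ref{t.main} therefore holds for left vector spaces over any division ring.
\end{rem}

\section{Definable bases and the role of Foundation}\label{s.further}

Over $\Q$, the functional $\ell$ in Theorem~\ref{t.local} can be read off from a basis.

\begin{cor}\label{c.od}
If $W(\Q,\lambda)$ has an ordinal definable basis, then every element of ${}^\lambda 2$ is ordinal definable.
\end{cor}
\begin{proof}
Let $B$ be such a basis, and for $b\in B$ let $b^*$ be the corresponding coordinate functional. The set $B_0=\{b\in B\mid b^*(\one)\neq0\}$ is finite and non-empty. The functional
\[
\ell=\frac1{|B_0|}\sum_{b\in B_0}\frac{b^*}{b^*(\one)}
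\]
is ordinal definable and satisfies $\ell(\one)=1$. The resolution determined by $B$ is also ordinal definable. By Theorem~\ref{t.local}, ${}^\lambda2$ has an ordinal definable well-ordering, and each of its elements is definable from its position in this ordering.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.hod}]
If $V=\HOD$, then $\AC$ holds and every set is ordinal definable, so every vector space has an ordinal definable basis.
For the converse, Corollary~\ref{c.od} shows that every set of ordinals is in $\HOD$. Then each ${}^\lambda2$ can be well-ordered, so $\AC$ holds by Fact~\ref{f.rubin}. Under $\AC$ every set is coded by a set of ordinals, and therefore $V=\HOD$.
\end{proof}

In particular, $W(\Q,\omega)$ has no ordinal definable basis in the iterated Sacks extension of $L$, where by weak homogeneity only the constructible reals are ordinal definable.

\medskip

Finally we show that Theorem~\ref{t.main} is not provable in $\ZFA$, set theory with atoms. The argument is the usual one for Galois descent.

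\begin{exm}\label{e.atoms}
Let $\mathcal N$ be the second Fraenkel model \cite[\S4.4]{jech-ac}. Its set of atoms $A$ is a disjoint union of pairs $\{a_n,b_n\}$ for $n\in\omega$, the group consists of the permutations which preserve each pair, and supports are finite. The sequence of pairs has no choice function in $\mathcal N$.
Let $F=\Q(A)$ be the field of rational functions with the atoms as variables. We claim that $\B(F)$ holds in $\mathcal N$.

Write $A_n=\bigcup_{k<n}\{a_k,b_k\}$. Let $U\in\mathcal N$ be a vector space over $F$, and take $m$ such that $A_m$ supports $U$ and its operations. For $n\ge m$, let $U_n$ be the set of vectors supported by $A_n$.
Given $v\in U_{n+1}$, let $\sigma$ be the transposition of $a_n$ and $b_n$, and put
\[
v'=v+\sigma(v),\qquad v''=a_nv+b_n\sigma(v).
\]
Both vectors are supported by $A_{n+1}$ and fixed by $\sigma$, so both lie in $U_n$. Moreover
\[
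v=(a_n-b_n)^{-1}(v''-b_nv').
\]
By induction every $U_n$ is contained in the span of $U_m$, so $U_m$ spans $U$.
Using $\AC$ in the surrounding universe, choose a basis $B\subseteq U_m$ of $U$. Then $A_m$ supports $B$, so $B\in\mathcal N$.
\end{exm}

\section{Questions}\label{s.questions}

The field in Example~\ref{e.atoms} cannot be well-ordered, and the proof of Theorem~\ref{t.main} needs a direct summand in \ref{i.summand} rather than just a subspace. This leaves two questions which we have not been able to answer.

\begin{enumerate}[label=\arabic*.]
\item Does $\B(\Q)$, or $\B(\mathbb F_2)$, imply $\AC$ in $\ZFA$?
\item Is it consistent with $\ZF+\neg\AC$ that every vector space over $\Q$ embeds into one with a basis?
\end{enumerate}

\end{document}
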